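# Fréchet–Lie groups without one-parameter subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every infinite-dimensional nuclear Fréchet space, for example $\mathbb R^{\mathbb N}$ or $C^\infty(S^1)$, carries a smooth abelian group law for which every continuous homomorphism from $\mathbb R$ is trivial. Among Fréchet spaces that are reflexive or have a Schauder basis, the Banach spaces are exactly those on which every Lie group is regular. We also construct a continuous homomorphism of Fréchet–Lie groups that is not smooth, and a smooth one whose kernel is not a Lie subgroup. This answers four questions of Milnor in the negative within the Fréchet category.

## 1. Introduction

Lie groups and manifolds are modelled on Hausdorff locally convex spaces. A map is *smooth* if it is continuous and all its iterated directional derivatives exist and are continuous. A *one-parameter subgroup* of $G$ is a continuous homomorphism $\mathbb R\to G$.

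The group $G$ *has an exponential function* if every $v\in L(G)$ is the initial velocity of a smooth one-parameter subgroup. It is *regular* if the equation $g^{-1}g'=\xi$, $g(0)=1$, is solvable for every smooth $\xi\colon[0,1]\to L(G)$, with $g(1)$ depending smoothly on $\xi$. Regular Lie groups have exponential functions.

The following questions about Lie groups with complete model spaces go back to Milnor [M82, M84]; see the surveys [G06, N].

1. Is every Lie group regular? Does it at least have an exponential function?
2. Are simply connected Lie groups with isomorphic Lie algebras isomorphic?
3. Is every continuous homomorphism of Lie groups smooth?
4. Is the kernel of a smooth homomorphism a Lie subgroup?

Our starting point is Glöckner's work on direct limits [G07]. Its Theorem 2.6 uses a hypothesis on charts to pass from continuous to smooth homomorphisms. A footnote to its Remark 2.9 records that no Lie group with complete model space was known to lack a smooth exponential function.

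### Previous results

Banach–Lie groups are regular, and Question 2 has a positive answer for regular groups [M84]. Questions 3 and 4 have positive answers for locally exponential groups [M82]. Hölder continuous homomorphisms are smooth [G05]. On *incomplete* model spaces, Glöckner found groups without an exponential function, and even without nontrivial smooth one-parameter subgroups [G02, G12].

For complete model spaces, Question 1 was still open in the 2026 monograph [GN26]. Han and Saluta [HS] then used Golod's nil algebras to construct a non-regular Lie group $H$ modelled on $\mathbb C^{(\mathbb N)}$. They also showed that $C^\infty(S^1,H)\rtimes\mathbb R$ has no exponential function. These groups are non-metrizable and non-abelian, and they have many one-parameter subgroups.

To my knowledge, Question 1 for Fréchet spaces and Questions 2–4 for complete spaces have remained open.

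### New results

A *smooth group law* on a Fréchet space $E$ is a group structure on the set $E$ with smooth multiplication and inversion. The resulting Lie group is diffeomorphic to $E$, hence contractible.

**Theorem A.** *Let $E$ be a non-normable real Fréchet space that is reflexive, or has a Schauder basis, or has no continuous norm. Then $E$ carries a smooth abelian group law with no exponential function. If $E$ is separable, the law can be chosen so that every one-parameter subgroup is trivial.*

The last assertion applies to every infinite-dimensional nuclear or Montel Fréchet space. The case $E=\mathbb R^{\mathbb N}$ also refutes [HN, Problem 9.2], which asks for an exponential function whenever $L(G)$ is a pro-Lie algebra.

**Corollary.** *For a Fréchet space $E$ that is reflexive or has a Schauder basis, the following are equivalent.*

- (i) *$E$ is normable.*
- (ii) *Every Lie group modelled on $E$ is regular.*
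- (iii) *Every Lie group modelled on $E$ has an exponential function.*
- (iv) *Simply connected Lie groups modelled on $E$ are determined by their Lie algebras.*

Indeed, (i) implies (ii), and (ii) implies (iii) and (iv), by [M84]. If (i) fails, the group in Theorem A violates (iii). It also violates (iv), because it has the same Lie algebra as $(E,+)$.

**Theorem B.** *There is a Lie group modelled on a nuclear Fréchet space that is isomorphic, as a topological group, to the Banach space $c_0$. The isomorphism onto $c_0$ is not differentiable.*

A subgroup $N\le G$ is an *initial Lie subgroup* if it has a Lie group structure such that a map from a manifold into $N$ is smooth exactly when it is smooth into $G$. This is weaker than being a submanifold.

**Theorem C.** *There is a regular Fréchet–Lie group $H$ containing every compact metrizable group as a topological subgroup. There is a smooth homomorphism from a regular Fréchet–Lie group to $H$ whose kernel is neither a submanifold nor an initial Lie subgroup.*

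Thus compact subgroups of Lie groups need not be Lie groups (compare [N, (FP9)]). Lie groups can also have arbitrarily small torsion subgroups, which settles the problem stated in [G06b].

Finally, the analytic examples of [HS] have Fréchet counterparts.

**Theorem D.** *There is a complex Fréchet algebra whose unit group is open, has continuous inversion, and is not regular. There is a complex analytic Fréchet–Lie group with no exponential function.*

Section 2 proves Theorem B with an explicit example, which already answers Questions 1–3. Sections 3–5 prove Theorem A. Sections 6 and 7 prove Theorems C and D and are independent of the rest.

We write $\mathbb N=\{1,2,\dots\}$ and $\omega=\mathbb R^{\mathbb N}$. We use freely that a map into a product is smooth if its components are, and that a smooth map with values in a closed subspace is smooth into that subspace. Standard facts about Fréchet spaces are in [MV].

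## 2. An explicit example

Consider the nuclear Fréchet space
$$\Lambda=\{x\in\mathbb R^{\mathbb N}:\ \|x\|_\varepsilon:=\sup_n|x_n|e^{-\varepsilon n}<\infty\ \text{ for all }\varepsilon>0\}.$$
Coordinatewise multiplication is continuous, since $\|xy\|_{2\varepsilon}\le\|x\|_\varepsilon\|y\|_\varepsilon$.

Let $\varphi\colon\mathbb R\to\mathbb R$ be smooth, with all derivatives of positive order bounded. Then $\varphi_*(x)=(\varphi(x_n))_n$ maps $\Lambda$ to itself and is Lipschitz for each norm. Taylor's formula gives
$$\|\varphi_*(x+h)-\varphi_*(x)-(\varphi')_*(x)h\|_{2\varepsilon}\le\sup|\varphi''|\;\|h\|_\varepsilon^2 .$$
Hence $d\varphi_*(x,h)=(\varphi')_*(x)h$. Since $\varphi'$ satisfies the same hypothesis, $\varphi_*$ is smooth by induction.

Taking $\varphi(t)=\sqrt{1+t^2}$ shows that
$$(x*y)_n=x_n\sqrt{1+y_n^2}+y_n\sqrt{1+x_n^2}$$
defines a smooth map $\Lambda\times\Lambda\to\Lambda$. By the addition formula for $\sinh$, it is an abelian group law with inverse $x\mapsto-x$. Call this Lie group $G$.

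**Proof of Theorem B.** Define $\Theta(u)=(\sinh(nu_n))_n$. The inequalities $|\sinh a|\le|a|e^{|a|}$ and $|\operatorname{arsinh}a|\le\log(1+2|a|)$ show that $\Theta$ is a group isomorphism $c_0\to G$. They also give
$$\|\Theta(u)\|_\varepsilon\le\|u\|_\infty/\varepsilon\quad\text{if }\|u\|_\infty\le\varepsilon/2,\qquad\qquad\|\Theta^{-1}(x)\|_\infty\le\varepsilon+2\|x\|_\varepsilon .$$
So $\Theta$ and $\Theta^{-1}$ are continuous at $0$, hence everywhere.

Let $v=(1,2,3,\dots)\in\Lambda$. If $t\mapsto\Theta^{-1}(tv)$ were differentiable at $0$, its derivative would be $(1,1,\dots)$, which is not in $c_0$. ∎

The group $G$ has no exponential function. A one-parameter subgroup with velocity $v$ would have coordinates $\sinh(nt)$, and this sequence is not in $\Lambda$ when $t\ne0$.

**Remarks.** (1) The first estimate shows that $\Theta$ is Lipschitz at $0$, hence smooth by [G05]. So $G$ is the direct limit of the constant sequence $G_n=c_0$ as a topological group, but not as a Lie group. The chart hypothesis in [G07, Theorem 2.6] therefore cannot be dropped.

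(2) A remark in [HS, §2] asserts that connected abelian Lie groups with Mackey-complete model space are regular. The example shows that this is false. The established theorem says that such a group is regular *if and only if* it is a quotient of its model space by a discrete subgroup; see [MT] and [G06, §4].

## 3. Almost additive curves far from all lines

The group of Section 2 still has many one-parameter subgroups. To remove them all, we use non-convex neighbourhoods, in the spirit of the non-locally convex twisted sums of Ribe, Kalton and Roberts.

A *gauge* on a finite-dimensional real vector space $V$ is a function $\mu\colon V\to[0,\infty)$ that is smooth and positive on $V\setminus\{0\}$ and satisfies $\mu(\lambda v)=|\lambda|\mu(v)$. The set $\{\mu\le1\}$ is a compact balanced neighbourhood of $0$. It need not be convex.

Fix an irrational number $\theta\in(0,1)$.

**Lemma 3.1.** *Let $m\ge2$ and $R\ge0$. There are a finite-dimensional space $V$, an odd polynomial map $\gamma\colon\mathbb R\to V$, and gauges $\mu_1,\dots,\mu_m$ on $V$ such that, with*
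$$W_k=\{\mu_k\le1\},\qquad c(s,t)=\gamma(s)+\gamma(t)-\gamma(s+t),$$
*the following hold.*

- (a) *$W_{k+1}+W_{k+1}\subseteq W_k$ for $k<m$. In particular, $2\mu_k\le\mu_{k+1}$.*
- (b) *$c(s,t)\in W_m$ whenever $|s|,|t|\le R$.*
- (c) *No $w\in V$ satisfies both $w-\gamma(1)\in W_2$ and $\theta w-\gamma(\theta)\in W_2$.*

*Proof.* Put $N=2^{m-1}$, $d=3N+2$ and $V=\mathbb R^d$. Define
$$\gamma(t)=(t,t^3,\dots,t^{2d-1}),\qquad z=\gamma(\theta)-\theta\gamma(1).$$

We claim that $z$ is not a linear combination of $N$ vectors $c(s_i,t_i)$. Such a relation would involve at most $d$ arguments of $\gamma$. Choose a $\mathbb Q$-linear map $\alpha\colon\mathbb R\to\mathbb R$ with $\alpha(1)=0$ and $\alpha(\theta)=1$. The values of $\gamma$ at $d$ distinct positive numbers are linearly independent, by Vandermonde. Since $\gamma$ and $\alpha$ are odd, some linear functional $\ell$ satisfies $\ell(\gamma(t))=\alpha(t)$ at all the arguments involved. Then $\ell(c(s_i,t_i))=0$ for all $i$, while $\ell(z)=1$. This proves the claim.

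Next, if $C$ is nonempty, compact and balanced, and $O\supseteq C$ is open, there is a gauge with $C\subseteq\{\mu\le1\}\subseteq O$. To see this, choose an open $\delta$-neighbourhood $O'$ of $C$ inside $O$. It is balanced. On the unit sphere, the radial function of $C$ is upper semicontinuous, and that of $O'$ is lower semicontinuous and strictly larger. A partition of unity gives a smooth function $\rho$ strictly between them, which we make even by averaging. Set $\mu(v)=|v|/\rho(v/|v|)$.

Now construct $W_m,\dots,W_1$ in this order, so that $z$ is not a sum of $2^{k-1}$ elements of $W_k$. For $k=m$ let
$$C=\{\lambda c(s,t):|\lambda|\le1,\ |s|,|t|\le R\},$$
and for $k<m$ let $C=W_{k+1}+W_{k+1}$. In both cases $C$ is compact and balanced, and $z$ is not a sum of $2^{k-1}$ elements of $C$. By compactness, the last property also holds for some open $O\supseteq C$. Choose $\mu_k$ with $C\subseteq W_k\subseteq O$.

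This gives (a), (b), and $z\notin W_1$. Property (c) follows from the identity
$$z=\theta\,(w-\gamma(1))-(\theta w-\gamma(\theta)).\qquad∎$$

## 4. Theorem A for spaces without a continuous norm

For each $n\in\mathbb N$, apply Lemma 3.1 with $m=n+1$ and $R=n$. Denote the resulting objects by $V_n,\gamma_n,c_n,\mu_{k,n},W_{k,n}$. By (a),
$$K=\Big\{u\in\prod_nV_n:\ \text{for each }k,\ u_n\in W_{k,n}\text{ for all large }n\Big\}$$
is an additive group.

Call a map $f=(f_n)\colon M\to K$ from a manifold *good* if:

- each $f_n$ is smooth, and
- for each $k$, every point of $M$ has a neighbourhood $U$ with $f_n(U)\subseteq W_{k,n}$ for all large $n$.

Good maps are closed under sums, negatives, and precomposition with smooth maps. By (b), the map $c=(c_n)\colon\mathbb R^2\to K$ is good.

**Lemma 4.1.** *There is a bijection $h\colon K\times\omega\to\omega$ with the following property. For any manifold $M$ and maps $f\colon M\to K$ and $s\colon M\to\omega$, the map $h\circ(f,s)$ is smooth if and only if $f$ is good and $s$ is smooth.*

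*Proof.* Choose a smooth non-increasing function $\beta\colon(0,\infty)\to[0,\infty)$ that vanishes on $[1,\infty)$ and tends to $\infty$ at $0$. Let $Z$ be the set of $(u,t)\in\prod_nV_n\times(0,\infty)^{\mathbb N}$ such that
$$d_{k,n}:=t_k+n\big(1-\mu_{k,n}(u_n)\big)>0\qquad\text{for all }k\le n.$$
Put $b_{k,n}=\beta(d_{k,n})$. This function vanishes near $u_n=0$, so it is smooth in $(u_n,t_k)$ on its domain. From $2\mu_{k,n}\le\mu_{k+1,n}$ we obtain
$$n\ge2,\ \ u_n\in W_{k+1,n}\quad\Longrightarrow\quad d_{k,n}>1\text{ and }b_{k,n}=0\text{ for all }t_k>0,\tag{4.1}$$
$$(u,t)\in Z,\ \ n\ge\max(k+1,t_{k+1})\quad\Longrightarrow\quad u_n\in W_{k,n}.\tag{4.2}$$
In particular, $u\in K$ whenever $(u,t)\in Z$. On $Z$ define
$$y_n=\Big(1+\sum_{k\le n}b_{k,n}\Big)u_n,\qquad s_k=\log t_k-\sum_{n\ge k}b_{k,n}.$$
The second sum is finite by (4.1).

*The map $\Phi(u,t)=(y,t)$ is a bijection $Z\to\prod_nV_n\times(0,\infty)^{\mathbb N}$.* For fixed $t$, the $u_n$ range independently over bounded open balanced sets $O_n\subseteq V_n$. Along each ray from $0$, the factor $B=1+\sum_{k\le n}b_{k,n}$ is non-decreasing and tends to $\infty$ at the boundary of $O_n$. Thus $u_n\mapsto Bu_n$ is a bijection $O_n\to V_n$. Its Jacobian determinant is
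$$B^{\dim V_n-1}\big(B+dB(u_n)u_n\big)>0.$$
By the finite-dimensional inverse function theorem, $u_n$ is a smooth function of $(y_n,t_1,\dots,t_n)$.

*The map $\Psi(u,t)=(u,s)$ is a bijection $Z\to K\times\omega$.* For fixed $u\in K$, the $t_k$ range independently over the intervals $(a_k,\infty)$, where
$$a_k=\max\Big(0,\ \max_{n\ge k}\,n(\mu_{k,n}(u_n)-1)\Big).$$
By (4.1), only finitely many $n$ matter here. On this interval $\partial s_k/\partial t_k\ge1/t_k>0$, and $s_k$ runs from $-\infty$ to $\infty$.

Set $h=\Phi\circ\Psi^{-1}$. Identify its target with $\omega$ using bases of the $V_n$ and the coordinates $\log t_k$.

Suppose that $h\circ(f,s)=(y,t)$ is smooth. Then each $f_n$ is smooth. Since each $t_{k+1}$ is locally bounded, (4.2) shows that $f$ is good. By (4.1), the sum defining $s_k$ is locally finite, so $s$ is smooth.

Conversely, suppose that $f$ is good and $s$ is smooth. Fix $k$. Near a given point of $M$, (4.1) shows that the equation determining $t_k$ involves only $s_k$ and a fixed finite set of the $f_n$. The finite-dimensional implicit function theorem shows that $t_k$ is smooth there. Hence all $t_k$, and then all $y_n$, are smooth. ∎

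Give $K\times\omega$ the manifold structure that makes $h$ a diffeomorphism. Let $H$ be an abelian Lie group and $\tau\colon H\to\mathbb R$ a smooth homomorphism. On $H\times K\times\omega$ define
$$(g,u,s)(g',u',s')=\big(gg',\ u+u'+c(\tau(g),\tau(g')),\ s+s'\big).\tag{4.3}$$
The smooth functions
$$u_n+\gamma_n(\tau(g))\quad(n\in\mathbb N),\qquad s_k\quad(k\in\mathbb N)\tag{4.4}$$
are additive for this product. Together with $g$, they separate points. So (4.3) is an abelian group law, with inverse $(g^{-1},-u,-s)$. It is smooth by Lemma 4.1.

*The function $\tau(g)$ vanishes on every one-parameter subgroup $(g(t),u(t),s(t))$ of this group.* Otherwise we can rescale time so that $\tau(g(t))=t$. Additivity and continuity of (4.4) then give $u_n(t)=tw_n-\gamma_n(t)$ for some $w_n\in V_n$. Since $u(1),u(\theta)\in K$, both $u_n(1)$ and $u_n(\theta)$ lie in $W_{2,n}$ for large $n$. This contradicts (c).

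**Proof of Theorem A when $E$ has no continuous norm.** By Bessaga and Pełczyński [BP], $E$ has a complemented subspace isomorphic to $\omega$. Hence $E\cong E\times\omega$.

Let $H_0=(E,+)$. Let $T_0$ be a nonempty countable set of nonzero continuous linear functionals on $E$, chosen to separate points if $E$ is separable.

Suppose we have $H_r$ and a countable set $T_r$ of smooth homomorphisms $H_r\to\mathbb R$. Let
$$H_{r+1}=H_r\times(K\times\omega)^{T_r},$$
with the law (4.3) in the factor indexed by $\tau\in T_r$. Let $T_{r+1}$ consist of the real components of the functions (4.4) for all these factors.

The projective limit
$$G=E\times\prod_{r\ge0}(K\times\omega)^{T_r}$$
is diffeomorphic to $E\times\omega\cong E$. Its group operations are smooth because their components are. Every element of $\bigcup_rT_r$ vanishes on every one-parameter subgroup of $G$.

The elements of $T_0$ have nonzero differential, so $G$ has no exponential function. If $E$ is separable, then $\bigcup_rT_r$ separates the points of $G$, so all one-parameter subgroups are trivial. ∎

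## 5. Theorem A for spaces with a continuous norm

We use the following form of a condition of Bellenot and Dubinsky [BD].

> **(∗)** There is a continuous norm $p_0$ on $E$ with this property. For every continuous seminorm $p$ there is a continuous seminorm $q$ such that, for every $\varepsilon>0$, some $e\in E$ and some $p_0$-continuous linear functional $f$ satisfy
> $$f(e)=1,\qquad p(e)\le\varepsilon,\qquad|f|\le\varepsilon q .$$

**Lemma 5.1.** *A non-normable Fréchet space with a continuous norm satisfies (∗) if it has a Schauder basis or is reflexive.*

*Proof.* Write $p^*(f)=\sup\{|f(x)|:p(x)\le1\}$ and $E'_p=\{f:p^*(f)<\infty\}$. Suppose (∗) fails. By rescaling, for every continuous norm $p_0$ there is then a continuous norm $p\ge p_0$ such that
$$\text{for every continuous seminorm }q,\quad p^*\text{ is bounded on }\{f\in E'_{p_0}:q^*(f)\le1\}.\tag{5.1}$$
This remains true when $p$ is enlarged.

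Suppose $E$ has a basis, with partial sum projections $P_m$. For a continuous seminorm $r$, put $\tilde r(x)=\sup_mr(P_mx)$. These seminorms define the topology. Take $p_0=\tilde r_0$, where $r_0$ is a continuous norm. Then all coordinate functionals are $p_0$-continuous. If $|g|\le r$, the functional $g\circ P_m$ therefore lies in $E'_{p_0}$, and it is dominated by $\tilde r$. Hence (5.1) gives $\tilde r\le C_rp$ for every $r$. So $E$ is normable, a contradiction.

Suppose $E$ is reflexive. Repeated use of (5.1) gives a fundamental sequence of norms $r_0\le r_1\le\cdots$ such that all the norms $r_l^*$ with $l>k$ are equivalent on $E'_{r_k}$. Let $X_k$ be $E'_{r_k}$ with the norm $r_{k+1}^*$. Then $X_k$ is a topological subspace of $X_{k+1}$.

We claim that $X_0$ is dense in every $X_k$. Otherwise, successive Hahn–Banach extensions give a nonzero linear functional on $E'=\bigcup_lX_l$ that vanishes on $X_0$ and is continuous on each $X_l$. It is bounded on equicontinuous sets. The strong dual of a reflexive Fréchet space is bornological, so this functional is evaluation at some $x\ne0$. But it vanishes on $X_0$, which forces $r_0(x)=0$. This proves the claim.

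Every $f\in E'$ is therefore a pointwise limit of an $r_1^*$-Cauchy sequence in $X_0$. Hence $E'=E'_{r_1}$. The unit ball of $r_1$ is then weakly bounded, hence bounded, and $E$ is normable. This is again a contradiction. ∎

We now prove the conclusions of Theorem A for every Fréchet space satisfying (∗).

Fix $p_0$ as in (∗) and a fundamental sequence $p_0\le p_1\le\cdots$. Choose continuous seminorms $p_0\le q_1\le q_2\le\cdots$ such that $q_j$ works for $p_j$ in (∗). Each finite-dimensional space below carries some fixed norm $|\cdot|$.

A *system of blocks* is a family of finite-dimensional spaces $Y_a$, linear maps $\iota_a\colon Y_a\to E$, and $p_0$-continuous linear maps $\pi_a\colon E\to Y_a$, such that
$$\pi_a\iota_a=\mathrm{id},\qquad\pi_a\iota_b=0\quad(a\ne b).$$
For a finite system, $P=\sum_a\iota_a\pi_a$ is a projection.

**Lemma 5.2.** *Given a finite system, a finite-dimensional space $Y$, an index $j\ge1$ and $\varepsilon>0$, one can add a block $(Y,\iota,\pi)$ with*
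$$p_j(\iota y)\le\varepsilon|y|,\qquad|\pi x|\le\varepsilon q_j(x).$$

*Proof.* Adding one dimension at a time, we may assume $Y=\mathbb R$. Choose $C$ with $p_j(Px),q_j(Px)\le Cp_0(x)$ for all $x$. Take $e,f$ from (∗) with parameter $\delta$, and put $e'=e-Pe$ and $f'=f-f\circ P$.

Then $\pi_ae'=0$ and $f'\iota_a=0$ for all $a$, and $f'$ is $p_0$-continuous. Moreover,
$$p_j(e')\le(1+C)\delta,\qquad|f'|\le(1+C)\delta q_j,\qquad|f'(e')-1|=|f(Pe)|\le C\delta^2 .$$
Take $\delta$ small and divide $f'$ by $f'(e')$. ∎

### 5.1. The inductive construction

The group law will be $x+x'$ plus a series of finite-rank corrections. For each seminorm $p_k$, all but finitely many corrections will either vanish near a given point or be extremely small in $p_k$.

After stage $n$ we will have a finite system of blocks. Let $H_n$ be the product of its spaces, and let $\pi^{(n)}=(\pi_a)_a\colon E\to H_n$. We will also have a smooth abelian group law $\oplus$ on $H_n$, with neutral element $0$ and inverse $y\mapsto-y$, such that the projection $H_n\to H_{n-1}$ is a homomorphism.

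The group $H_n$ is a simply connected finite-dimensional abelian Lie group. We can therefore choose a finite set $T_n$ of smooth homomorphisms $H_n\to\mathbb R$ that separates points. We regard functions on $H_n$ also as functions on the later groups and, through $\pi^{(n)}$, on $E$.

At stage $0$, take one block with $Y=\mathbb R$, and let $H_0=(\mathbb R,+)$ and $T_0=\{\mathrm{id}\}$. Stage $n\ge1$ uses some $\tau_n\in T_0\cup\dots\cup T_{n-1}$. By a diagonal enumeration, we arrange that every element of $\bigcup_rT_r$ is used at infinitely many stages. Stage $n$ has three steps.

**Step 1: the finite-dimensional law.** Apply Lemma 3.1 with
$$m=4n,\qquad R=\sup\{|\tau_n(x)|:p_0(x)\le n\}<\infty .$$
Denote the resulting objects by $V_n,\gamma_n,c_n,\mu_{k,n},W_{k,n}$. On $H_{n-1}\times V_n^n$ define
$$(g,u)\oplus(g',u')=\big(g\oplus g',\ (u_j+u_j'+c)_{j=1}^n\big),\qquad c=c_n(\tau_n(g),\tau_n(g')).$$
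The functions $u_j+\gamma_n(\tau_n(g))$ are additive, so this is a smooth abelian group law. Its inverse is $(-g,-u)$.

Choose a smooth $\chi\colon\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $1\le j<n$, put
$$\psi_j(v)=\chi(\mu_{4j,n}(v))\,v.$$
This map is smooth and odd. It takes values in $W_{4j,n}$ and is the identity on $W_{4j+1,n}$.

Change coordinates on $V_n^n$ by the odd triangular diffeomorphism
$$y_n=u_n,\qquad y_j=u_j-\psi_j(u_{j+1})\quad(j<n).$$
In the new coordinates, the $j$th component of a product is $y_j+y_j'+C_{j,n}$, where $C_{n,n}=c$ and
$$C_{j,n}=c+\psi_j(u_{j+1})+\psi_j(u'_{j+1})-\psi_j(u_{j+1}+u'_{j+1}+c)\qquad(j<n).\tag{5.2}$$
Note that $C_{j,n}$ depends only on $g,g'$ and on the $y_i,y_i'$ with $i>j$.

**Step 2: placing the coordinates in $E$.** For $j=n,n-1,\dots,1$, in this order, add a block $(V_n,\iota_{j,n},\pi_{j,n})$ representing the coordinate $y_j$.

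When block $(j,n)$ is to be chosen, $C_{j,n}$ is already determined as a function on $E\times E$. It is a smooth function of finitely many $p_0$-continuous functionals. So each of its derivatives is bounded, with respect to $p_0$, on $p_0$-bounded sets. Lemma 5.2 therefore lets us arrange both of the following.

- **(I)** If $q_j(x)\le n$, then $\pi_{j,n}(x)\in W_{4n,n}$.
- **(II)** As a map $(E,p_0)^2\to(E,p_j)$, the function $\iota_{j,n}C_{j,n}$ and its derivatives of order at most $n$ have norm at most $4^{-n}$ wherever $p_0(x),p_0(x')\le n$.

**Step 3: separating points.** This step is omitted if $E$ is not separable. If $E$ is separable, fix in advance a sequence $(\ell_n)$ of $p_0$-continuous functionals that separates points.

Let $P$ be the projection of the current system and put $f=\ell_n-\ell_n\circ P$. If $f\neq0$, choose $e\in\ker P$ with $f(e)=1$. Add the block $(\mathbb R,\,t\mapsto te,\,f)$, and take the direct product of the current group with $(\mathbb R,+)$. If $f=0$, add nothing.

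This completes stage $n$. In the separable case, $\ell_n$ factors through $\pi^{(n)}$.

### 5.2. The group law on $E$

Write $u_{j,n}(x)$ for the coordinate $u_j$ of stage $n$, viewed as a function on $E$. We have $u_j=y_j+\psi_j(u_{j+1})$ for $j<n$, and $u_n=y_n$. So (I) and Lemma 3.1(a) give
$$q_j(x)\le n\quad\Longrightarrow\quad u_{j,n}(x)\in W_{4j-1,n}.\tag{5.3}$$

Let $j<n$ and $q_{j+1}(x),q_{j+1}(x')\le n$. By (5.3), $u_{j+1}$ and $u'_{j+1}$ lie in $W_{4j+3,n}$. Since $p_0\le q_{j+1}$, the choice of $R$ gives $c\in W_{4n,n}$. Thus all three arguments of $\psi_j$ in (5.2) lie in $W_{4j+1,n}$, where $\psi_j$ is the identity. Hence
$$j<n,\quad q_{j+1}(x),q_{j+1}(x')\le n\quad\Longrightarrow\quad C_{j,n}(x,x')=0.\tag{5.4}$$

Define
$$x*x'=x+x'+\sum_{n=1}^\infty\sum_{j=1}^n\iota_{j,n}C_{j,n}(x,x').$$

*Convergence and smoothness.* Fix $k\ge1$, and let $E_k$ be the Banach completion of $(E,p_k)$. For an integer $r\ge k$, consider the open set where $q_k(x),q_k(x')<r$. These sets cover $E\times E$.

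On this set, the terms with $n\ge r$ and $j<k$ vanish by (5.4). The terms with $n\ge r$ and $j\ge k$ satisfy (II) with $p_k$ in place of $p_j$. Since $\sum n4^{-n}<\infty$, their sum converges in $E_k$ absolutely and uniformly, together with all derivatives. Only finitely many terms remain.

So the series converges absolutely in $E$, and its sum is smooth into every $E_k$. As $E$ is a closed subspace of $\prod_kE_k$, the map $*$ is smooth.

*Group axioms.* Let $y,y',y''$ be the families of block coordinates of $x,x',x''$. The definition can be rewritten as
$$x*x'=x+x'+\sum_a\iota_a\big((y\oplus y')_a-y_a-y_a'\big).$$
Applying $\pi_a$ shows that $x*x'$ has block coordinates $y\oplus y'$. Therefore both $(x*x')*x''$ and $x*(x'*x'')$ equal
$$x+x'+x''+\sum_a\iota_a\big((y\oplus y'\oplus y'')_a-y_a-y_a'-y_a''\big).$$
The rewritten definition also gives commutativity, $x*0=x$ and $x*(-x)=0$. Thus $G=(E,*)$ is an abelian Lie group, and every $\pi^{(n)}\colon G\to H_n$ is a smooth homomorphism.

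*One-parameter subgroups.* Let $\eta\colon\mathbb R\to G$ be a continuous homomorphism, and let $\tau\in\bigcup_rT_r$. Suppose $\tau\circ\eta\ne0$. After rescaling time, $\tau(\eta(t))=t$.

Choose $n\ge\max\{q_1(\eta(1)),q_1(\eta(\theta))\}$ with $\tau_n=\tau$. The map $t\mapsto u_{1,n}(\eta(t))+\gamma_n(t)$ is continuous and additive, so it equals $tw$ for some $w\in V_n$. By (5.3),
$$w-\gamma_n(1)\in W_{3,n},\qquad\theta w-\gamma_n(\theta)\in W_{3,n}.$$
Since $W_{3,n}\subseteq W_{2,n}$, this contradicts Lemma 3.1(c).

Hence $\pi^{(n)}\circ\eta=0$ for all $n$. Since $\pi^{(0)}$ is a nonzero linear functional, $G$ has no exponential function. If $E$ is separable, the maps $\pi^{(n)}$ separate points by Step 3, so $\eta=0$. Together with Lemma 5.1 and Section 4, this proves Theorem A. ∎

The proof leaves open only those non-normable Fréchet spaces that have a continuous norm and fail (∗).

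## 6. Compact subgroups and kernels

Suppose a regular Lie group $L$ is diffeomorphic to a Fréchet space $F$. Then $L^{\mathbb N}$, with the product topology, is a Lie group diffeomorphic to $F^{\mathbb N}$ (compare [HN]). It is regular, as one checks componentwise. We construct such an $L$ containing the general linear group of a Hilbert space.

Let $J$ be a complex Fréchet algebra whose topology is given by submultiplicative seminorms. Let $G(J)$ be the group of invertible elements of $\mathbb C1\oplus J$ that lie in $1+J$. We use the following result of [G02, GN12]: *if $G(J)$ is open in $1+J$, then the unit group $\mathbb C^\times\times G(J)$, and hence $G(J)$, is a regular Lie group.*

Let $\mathcal B$ be the algebra of bounded operators on the complex Hilbert space $\ell^2$. Put
$$A=\{a\in C^\infty(\mathbb R^2,\mathcal B):\operatorname{supp}a\subseteq[0,1]^2\},\qquad(ab)(x,y)=\int a(x,z)b(z,y)\,dz .$$
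The norms $\|a\|_r=\max_{i,j\le r}\sup\|\partial_x^i\partial_y^ja\|$ are submultiplicative. They satisfy $\|a^n\|_r\le\|a\|_r^2\|a\|_0^{n-2}$ for $n\ge2$. The Neumann series therefore shows that $G(A)$ is open in $1+A$.

**Lemma 6.1.** *The identity map of $G(A)$ is smoothly homotopic to the constant map $1$.*

*Proof.* We use the Eilenberg swindle, as in [K].

The maps $\delta_t(a)(x,y)=t^{-1}a(x/t,y/t)$, for $\frac12\le t\le1$, are algebra endomorphisms of $A$, jointly smooth in $(t,a)$. The formula
$$\rho\big((a_{ij})\big)(x,y)=2\sum_{i,j\in\{0,1\}}a_{ij}(2x-i,2y-j)$$
defines a continuous homomorphism $M_2(A)\to A$, and $\delta_{1/2}(a)=\rho(\operatorname{diag}(a,0))$. So it suffices to contract the map $g\mapsto\operatorname{diag}(g,1)$ in $G(M_2(A))$.

Choose isometries $S_1,S_2,\dots$ of $\ell^2$ whose ranges form an orthogonal decomposition of $\ell^2$. The unitary
$$U=\begin{pmatrix}S_1&1-S_1S_1^*\\0&S_1^*\end{pmatrix}$$
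conjugates $\operatorname{diag}(a,0)$ to $\operatorname{diag}(S_1aS_1^*,0)$. Write $U=e^{iT}$ with $T$ bounded and self-adjoint, and conjugate by $e^{itT}$. This reduces the problem to contracting the map $1+a\mapsto1+S_1aS_1^*$ in $G(A)$. With respect to the decomposition of $\ell^2$, that map is
$$g\mapsto\operatorname{diag}(g,1,1,\dots).$$

Let $R_t$ be the $2\times2$ rotation through the angle $t\in[0,\pi/2]$. The path
$$\operatorname{diag}(g,1)\,R_t\operatorname{diag}(1,g^{-1})\,R_t^{-1}$$
joins $\operatorname{diag}(g,g^{-1})$ to $1$. Use it backwards, with $g^{-1}$ in place of $g$, on the pairs $(2,3),(4,5),\dots$. Then use it forwards on the pairs $(1,2),(3,4),\dots$. This gives
$$\operatorname{diag}(g,1,1,\dots)\ \simeq\ \operatorname{diag}(g,g^{-1},g,g^{-1},\dots)\ \simeq\ 1.$$
These homotopies are smooth, because repeating a $2\times2$ block along the diagonal is a bounded homomorphism $M_2(\mathcal B)\to\mathcal B$. Reparametrize the homotopies to be stationary near their ends, and concatenate them. ∎

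**Proof of Theorem C.** Let
$$PA=\{a\in C^1([0,1],A):a(0)=0\},\qquad\Omega A=\{a\in PA:a(1)=0\}.$$
The groups $G(PA)$ and $G(\Omega A)$ consist of the based $C^1$ paths and loops in $G(A)$. They are open in $1+PA$ and $1+\Omega A$, so they are regular Lie groups.

The map $g\mapsto g^{-1}g'$ is a diffeomorphism $G(PA)\to C([0,1],A)$. Its inverse is the Picard series
$$\xi\mapsto\sum_{n\ge0}D_n,\qquad D_0=1,\quad D_n(t)=\int_0^tD_{n-1}(s)\xi(s)\,ds.\tag{6.1}$$
This is a holomorphic function of $\xi$, by the usual factorial estimates in each submultiplicative norm.

Lemma 6.1 gives a smooth map $\sigma\colon G(A)\to G(PA)$ with $\sigma(g)(1)=g$. Then $(g,l)\mapsto\sigma(g)l$ is a diffeomorphism
$$L:=G(A)\times G(\Omega A)\longrightarrow G(PA),$$
with inverse $p\mapsto(p(1),\sigma(p(1))^{-1}p)$. So the direct product group $L$ is regular and diffeomorphic to a Fréchet space. Let $H=L^{\mathbb N}$.

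Choose a real function $\phi\in C_c^\infty(0,1)$ with $\int\phi^2=1$. The map
$$g\mapsto1+\phi(x)\phi(y)(g-1)$$
is a smooth homomorphism and a topological embedding $GL(\ell^2)\to G(A)$. Hence $H$ contains every countable product of finite-dimensional unitary groups. By the Peter–Weyl theorem, it contains every compact metrizable group.

For the second assertion, let $\mathcal P$ be the Banach–Lie group of $C^1$ paths in $SU(2)$ that start at $1$. It is diffeomorphic to $C([0,1],\mathfrak{su}(2))$, so $\mathcal P^{\mathbb N}$ is a regular Fréchet–Lie group. Evaluation at the endpoint, followed by $SU(2)\subseteq L$, gives a smooth homomorphism $\mathcal P^{\mathbb N}\to H$. Its kernel is $N=\Omega^{\mathbb N}$, where $\Omega\subseteq\mathcal P$ is the group of based loops.

Choose a smooth map $\mathbb R^3\to SU(2)$ that equals $1$ outside a compact subset of $(0,1)^3$ and has degree one. Viewing its last variable as the loop parameter gives a smooth map $\alpha\colon\mathbb R^2\to\mathcal P$ with values in $\Omega$ and $\alpha(0)=1$. It represents a nonzero element of $\pi_2(\Omega)$.

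Suppose $N$ were a submanifold or an initial Lie subgroup. Then the map $\alpha^{\mathbb N}\colon(\mathbb R^2)^{\mathbb N}\to N$ and the projections $N\to\Omega$ would be continuous for the manifold topology of $N$. Take a contractible open neighbourhood $O$ of $1$ in $N$. Its preimage under $\alpha^{\mathbb N}$ contains the whole $n$th factor $\mathbb R^2$ for large $n$. So the copy of $\alpha$ in the $n$th factor is null-homotopic in $O$. Projecting to that factor shows that $\alpha$ is trivial in $\pi_2(\Omega)$, a contradiction. ∎

## 7. Complex analytic examples

The use of Golod's algebra and the final semidirect product are due to Han and Saluta [HS]. The new ingredient is a Fréchet completion in which inversion remains holomorphic.

**Proof of Theorem D.** By [Go] (see also [HS, §2]), there is a graded complex algebra $R=\bigoplus_{n\ge1}R_n$, generated by the finite-dimensional space $R_1$, in which every element is nilpotent and every $R_n$ is nonzero. Fix a norm on $R_1$, and give $R_n$ the quotient norm from its $n$th projective tensor power. Then $\|xy\|\le\|x\|\|y\|$ for homogeneous $x,y$.

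*The curve.* For an entire function $\xi\in\mathcal O(\mathbb C,R_1)$, define $D_n(t)\in R_n$ by (6.1). We claim that the continuous polynomial $\xi\mapsto D_n(1)$ is not identically zero.

It extends continuously to $L^1([0,1],R_1)$, in which the entire functions are dense. For $a_1,\dots,a_n\in R_1$, its value at a suitable step function is the degree $n$ part of $e^{t_1a_1}\cdots e^{t_na_n}$. The coefficient of $t_1\cdots t_n$ is $a_1\cdots a_n$, which can be nonzero. This proves the claim.

By Baire's theorem, we can fix $\xi\in\mathcal O(\mathbb C,R_1)$ with $D_n(1)\ne0$ for all $n$.

*The algebra.* For $x\in\prod_nR_n$, let $Q_n(x)$ be the degree $n$ part of $x+x^2+\cdots$. Put $R_{\le m}=R_1\oplus\dots\oplus R_m$. The algebraic sets $\{x^N=0\}$ cover this finite-dimensional space, so by Baire's theorem one of them is the whole space. Hence $Q_n$ vanishes on $R_{\le m}$ for all large $n$.

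Let $m(n)$ be the largest $m\in\{0,\dots,n\}$ such that $Q_n$ vanishes on $R_{\le m}$. Then $m(n)\to\infty$. We can therefore choose non-decreasing weights $w_k\colon\mathbb N\to[1,\infty)$ such that, for all $k\ge0$ and $n\ge1$,
$$w_0(n)\ge\|D_n(1)\|^{-1},\qquad w_{k+1}(n)\ge w_k(2n),\qquad w_{k+1}(m(n)+1)\ge n!\,w_k(n).$$
Let
$$J=\Big\{x\in\prod_nR_n:\ \|x\|_k:=\sum_nw_k(n)\|x_n\|<\infty\text{ for all }k\Big\}.$$
This is a Fréchet space, and $\|xy\|_k\le\|x\|_{k+1}\|y\|_{k+1}$.

The polynomial $Q_n$ vanishes at the truncation of $x$ to degrees at most $m(n)$. Comparing the powers of $x$ with those of this truncation gives
$$\|Q_n(x)\|_k\le w_k(n)\,n^2(1+\|x\|_0)^n\sum_{i>m(n)}\|x_i\|\le\frac{n^2(1+\|x\|_0)^n}{n!}\,\|x\|_{k+1}.\tag{7.1}$$
So $Q=\sum_nQ_n\colon J\to J$ is holomorphic, and $(1-x)^{-1}=1+Q(x)$. Thus $\mathbb C1\oplus J$ has the open unit group $\mathbb C^\times\times(1+J)$, with holomorphic inversion.

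A solution of $g'=g\xi$, $g(0)=1$, on $[0,1]$ would have homogeneous components $D_n$. But $\sum_nw_0(n)\|D_n(1)\|=\infty$. So there is no solution, and the unit group is not regular.

*A group with no exponential function.* Taking suprema over compact discs in (7.1) shows that $1+\mathcal O(\mathbb C,J)$ is a complex analytic Fréchet–Lie group. The group $\mathbb C$ acts on it holomorphically by translation. Form the semidirect product
$$(F,z)(\tilde F,\tilde z)=\big(F\cdot\tilde F(\,\cdot+z),\ z+\tilde z\big).$$
A smooth one-parameter subgroup with velocity $(\xi,1)$ would have the form $(F_t,t)$ and would satisfy $F_{t+s}(0)=F_t(0)F_s(t)$. Differentiating at $s=0$ shows that $g(t)=F_t(0)$ solves $g'=g\xi$, $g(0)=1$. We have just seen that this is impossible. ∎

## References

- [BD] S. F. Bellenot and E. Dubinsky, *Fréchet spaces with nuclear Köthe quotients*, Trans. Amer. Math. Soc. 273 (1982), 579–594.
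- [BP] C. Bessaga and A. Pełczyński, *On a class of $B_0$-spaces*, Bull. Acad. Polon. Sci. Cl. III 5 (1957), 375–377.
- [G02] H. Glöckner, *Algebras whose groups of units are Lie groups*, Studia Math. 153 (2002), 147–177.
- [G05] H. Glöckner, *Hölder continuous homomorphisms between infinite-dimensional Lie groups are smooth*, J. Funct. Anal. 228 (2005), 419–444.
- [G06] H. Glöckner, *Fundamental problems in the theory of infinite-dimensional Lie groups*, J. Geom. Symmetry Phys. 5 (2006), 24–35; arXiv:math/0602078.
- [G06b] H. Glöckner, *Direct limit groups do not have small subgroups*, arXiv:math/0602407.
- [G07] H. Glöckner, *Direct limits of infinite-dimensional Lie groups compared to direct limits in related categories*, J. Funct. Anal. 245 (2007), 19–61; arXiv:math/0606078.
- [G12] H. Glöckner, *Regularity properties of infinite-dimensional Lie groups, and semiregularity*, arXiv:1208.0715.
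- [GN12] H. Glöckner and K.-H. Neeb, *When unit groups of continuous inverse algebras are regular Lie groups*, Studia Math. 211 (2012), 95–109.
- [GN26] H. Glöckner and K.-H. Neeb, *Infinite-Dimensional Lie Groups*, arXiv:2602.12362.
- [Go] E. S. Golod, *On nil-algebras and finitely approximable $p$-groups*, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 273–276.
- [HN] K. H. Hofmann and K.-H. Neeb, *Pro-Lie groups which are infinite-dimensional Lie groups*, arXiv:math/0609684.
- [HS] Z. Han and F. Saluta, *Completeness of the model space does not force regularity for infinite-dimensional Lie groups*, arXiv:2607.28557.
- [K] N. H. Kuiper, *The homotopy type of the unitary group of Hilbert space*, Topology 3 (1965), 19–30.
- [M82] J. Milnor, *On infinite-dimensional Lie groups*, preprint, Institute for Advanced Study, 1982. Cited here as quoted in [G06].
- [M84] J. Milnor, *Remarks on infinite-dimensional Lie groups*, in: Relativity, Groups and Topology II, North-Holland, 1984, 1007–1057.
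- [MT] P. W. Michor and J. Teichmann, *Description of infinite dimensional abelian regular Lie groups*, J. Lie Theory 9 (1999), 487–489.
- [MV] R. Meise and D. Vogt, *Introduction to Functional Analysis*, Oxford University Press, 1997.
- [N] K.-H. Neeb, *Towards a Lie theory of locally convex groups*, Japan. J. Math. 1 (2006), 291–468.
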